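\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\CL{\mathcal{L}}
\def\CD{\mathcal{D}}
\def\CI{\mathcal{I}}
\def\CJ{\mathcal{J}}
\def\CE{\mathcal{E}}
\def\CF{\mathcal{F}}
\def\Hess{\operatorname{Hess}}
\def\Capa{\operatorname{Cap}}
\def\Vol{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title{The Eyring--Kramers Law for Hypoelliptic Gradient Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V_1,\dots,V_d$ be vector fields satisfying H\"ormander's condition on a compact manifold. We study the diffusion which descends the horizontal gradient of a generic potential $U$ and is driven by noise of size $\eps$ along the $V_i$, and we find the sharp asymptotics of all its exponentially small eigenvalues. The rank and the step are arbitrary. The exponential rate is the elliptic one, but the Eyring--Kramers prefactor is not. It contains a factor $\eps^{2k}$, where $k$ is the first level of the derived flag of the $V_i$ on which the Hessian of $U$ at the saddle point takes negative values, and its constant solves a finite-dimensional Gaussian variational problem.

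As an application we obtain a necessary and sufficient condition for the convergence of hypoelliptic simulated annealing along slowly varying cooling schedules. The critical logarithmic schedule does not depend on the vector fields, and the algorithm converges along it if and only if $k\le 1$.
\end{abstract}
\maketitle

\section{Introduction}

We are interested in the small noise behaviour of the diffusion
\begin{equation}\label{e:SDE}
dY_t=-\frac12\sum_{i=1}^d (V_iU)(Y_t)\,V_i(Y_t)\,dt+\eps\sum_{i=1}^d V_i(Y_t)\circ dB^i_t
\end{equation}
on a compact manifold $M$. Here $U$ is a smooth potential, and the vector fields $V_i$ satisfy H\"ormander's condition and preserve a smooth measure $\mu$ (the last requirement is dropped in Section~\ref{sec:prep}). Typical examples are invariant vector fields on $SU(2)$ or on a compact nilmanifold. The process is reversible for $e^{-U/\eps^2}\mu$, although $d$ may be much smaller than the dimension of $M$.

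For this reason Baudoin, Hairer and Teichmann \cite{BHT} proposed \eqref{e:SDE} as a simulated annealing algorithm on compact homogeneous spaces. They compared it with an Ornstein--Uhlenbeck process and, assuming a Driver--Melcher inequality, bounded its spectral gap from below by a multiple of $e^{-2D/\eps^2}$. The constant $D$ measures the distance between $U$ and a rescaled logarithm of the heat kernel. They suggested that the degeneracy of the noise is paid for by a larger constant in the cooling schedule. The aim of this article is to compute the cost of the degeneracy exactly.

The answer involves the \emph{derived flag}
$$
D^0=\operatorname{span}(V_1,\dots,V_d)\;,\qquad D^{j+1}=D^j+[D^j,D^j]\;.
$$
Let $U$ be generic, let $m$ be a local minimum which is not global, and let $z$ be the saddle point through which its well is left. Let $k$ be the first index such that the Hessian of $U$ at $z$ takes negative values on $D^k$. We show that the eigenvalue associated with $m$ is
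\begin{equation}\label{e:EK}
\lambda=(1+o(1))\;\frac{\omega}{4\pi}\;\eps^{2k}\,\sqrt{\frac{\det\Hess_mU}{|\det\Hess_zU|}}\;e^{-(U(z)-U(m))/\eps^2}
\end{equation}
(see Theorem~\ref{theo:EK}). The number $\omega>0$ is obtained by linear algebra from $\Hess_zU$ and the brackets at $z$. For $k=0$ it is the modulus of the negative eigenvalue of the horizontal Hessian. Every level of the flag occurs for an open set of potentials.

The mechanism is the following. The crossing takes place in a Euclidean ball of radius of order $\eps$ around $z$. If the Hessian is positive on $D^0$, the horizontal coordinates form a confined Ornstein--Uhlenbeck process. The diffusion then advances only through the L\'evy areas of this process, which is slower by a factor $\eps^2$. If the new directions are confined too, they spread over the ball and form areas in their turn, also with each other. This is why the relevant filtration is not the one by bracket length, which governs the Carnot--Carath\'eodory metric and the heat kernel. The bracket $[[V_1,V_2],[V_1,V_3]]$ costs no more than $[V_1,[V_1,V_2]]$.

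Now let $\eps=\eps(t)$ decrease slowly to zero, and let $H$ and $k$ be the depth and the index attached to the deepest non-global well. We prove that the process converges to the global minimum if and only if
$$
\int^\infty \eps(t)^{2k}\,e^{-H/\eps(t)^2}\,dt=\infty
$$
(see Theorem~\ref{theo:anneal} for the class of schedules). For $\eps(t)=c/\sqrt{\log(2+t)}$ the threshold is therefore $c^2=H$, whatever the vector fields. At the threshold the algorithm succeeds exactly when $k\le1$.

In the elliptic case \eqref{e:EK} is the classical law of Eyring and Kramers, proved in \cite{BEGK,BGK,HKN}. Other powers of $\eps$ are known to arise there from degenerate saddles \cite{BG}, whereas our saddles are non-degenerate. The hypoelliptic versions of the law in \cite{HHS,BLM} concern operators of Kramers--Fokker--Planck type whose linearisation at a critical point is still hypoelliptic. This fails for \eqref{e:SDE} as soon as $D^0\ne TM$, because the linearised drift and noise both lie in $D^0$. The gradient bound assumed in \cite{BHT} has recently been established on all compact manifolds \cite{BY}, but it does not identify the exponential rate and we do not use it. The threshold for elliptic annealing is due to Holley, Kusuoka and Stroock \cite{HKS}, and the integral test for finite state spaces to Hajek \cite{Haj}.

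Our rough estimates follow the path method of \cite{HS,HKS}. The comparison of a test function with a flow is taken from the potential-theoretic approach to metastability \cite{BEGK,LMS}, see also \cite{MS}. The new part is the local analysis of Section~\ref{sec:saddle}.

\section{Preparations from functional analysis}\label{sec:prep}

Let $M$ be a compact connected manifold of dimension $n$ without boundary, and let $\mu$ be a probability measure on $M$ with a smooth positive density. Let $V_1,\dots,V_d$ be smooth vector fields whose iterated brackets span every tangent space. With adjoints taken in $L^2(\mu)$, put
$$
\Gamma(f,g)=\sum_{i}V_if\,V_ig\;,\qquad
\CL_\eps=-\frac{\eps^2}{2}\sum_iV_i^*V_i-\frac12\Gamma(U,\cdot\,)\;.
$$
If the $V_i$ preserve $\mu$, then $\CL_\eps$ is the generator of \eqref{e:SDE}. In general we let $Y$ be the diffusion generated by $\CL_\eps$. It is reversible for the probability measure $\mu_\eps$ proportional to $e^{-U/\eps^2}\mu$. The operator $-\CL_\eps$ has discrete spectrum $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, given by the min-max principle for the ratio $\CI(f)/\|f\|^2$ on smooth functions, where
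$$
\CI(f)=\frac{\eps^2}{2}\int\Gamma(f,f)\,e^{-U/\eps^2}d\mu\;,\qquad \|f\|^2=\int f^2e^{-U/\eps^2}d\mu\;.
$$
Throughout, $\eps$ is small. The constants $C$, $N$ and $\delta>0$ may change from line to line. They do not depend on $\eps$ or on $f$, and all $o(1)$ terms are uniform in $f$.

Write $B(x,r)$ for the Carnot--Carath\'eodory balls and $f_B$ for the $\mu$-average of $f$ over $B$. We use three classical facts. For all $x$ and all small $r$,
\begin{equation}\label{e:Jer}
\mu(B(x,r))\ge r^N\;,\qquad \int_{B(x,r)}(f-f_{B(x,r)})^2d\mu\le Cr^2\int_{B(x,2r)}\Gamma(f,f)\,d\mu\;,
\end{equation}
see \cite{NSW,Jer}. Moreover, by the subelliptic estimate of \cite{Hor}, there is $\kappa>0$ such that
\begin{equation}\label{e:Sob}
\|f\|^2_{L^{2+2\kappa}(\mu)}\le C\int\bigl(\Gamma(f,f)+f^2\bigr)\,d\mu\;.
\end{equation}
We abbreviate $\bar f(x)=f_{B(x,\eps^2)}$.

\begin{proposition}\label{prop:rough}
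Let $L$ be either a constant or the sum of $U$ and a constant. Let $m\in M$, and let $A$ be a Borel set such that every $x\in A$ is joined to $m$ by a continuous path on which $U\le L(x)$. Then, uniformly in $L$, $m$ and $A$,
$$
\int_A\bigl(f-\bar f(m)\bigr)^2e^{-L/\eps^2}d\mu\le\eps^{-N}\CI(f)\;.
$$
\end{proposition}

\begin{proof}
Put $r=\eps^2$. By \eqref{e:Jer} an $r$-separated set has at most $\eps^{-N}$ points. The functions $U$ and $L$ oscillate by at most $Cr$ on a ball of radius $6r$. If $x'$ is within distance $2r$ of $x$, the Poincar\'e inequality on $B(x,3r)$ therefore gives
$$
\bigl(\bar f(x)-\bar f(x')\bigr)^2+\int_{B(x,r)}\bigl(f-\bar f(x)\bigr)^2d\mu\le\eps^{-N}e^{U(x)/\eps^2}\CI(f)\;.
$$
Take $x\in A$ and a maximal $r$-separated subset of the path joining it to $m$. As the path is connected, this subset links $x$ to $m$ in at most $\eps^{-N}$ steps of length at most $2r$. Hence $(\bar f(x)-\bar f(m))^2\le\eps^{-N}e^{L(x)/\eps^2}\CI(f)$. It remains to sum over the balls $B(x,r)$ centred at a maximal $r$-separated subset of $A$.
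\end{proof}

\begin{remark}
This already removes the sub-Riemannian structure from the exponential rate. Let $U$ be any smooth function with a global minimum at $m$. Let $H$ be the infimum of the numbers $H'$ such that every $x$ is joined to $m$ by a path on which $U\le U(x)+H'$. Taking $L=U+H+\eps^2$ gives $\lambda_1\ge\eps^Ne^{-H/\eps^2}$.
\end{remark}

\section{The effective diffusion at a saddle point}\label{sec:saddle}

Let $\CD^{-1}=0$, let $\CD^0$ be the $C^\infty(M)$-module generated by the $V_i$, and for $j\ge0$ let $\CD^{j+1}$ be generated by $\CD^j$ and the brackets of two elements of $\CD^j$. The spaces $D^j_x=\{X(x):X\in\CD^j\}$ form Cartan's derived flag, and they exhaust $T_xM$. We call a point \emph{regular} if all the dimensions $\dim D^j_x$ are constant near it. Regular points form an open dense set. For left-invariant vector fields on a Lie group, or on its quotient by a discrete subgroup, every point is regular.

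Near a regular point $z$, the elements of $\CD^j$ are the sections of the vector bundle $D^j$. The bracket then induces a bilinear map $D^j_z\times D^j_z\to D^{j+1}_z/D^j_z$ whose values span the target.

A critical point $z$ of $U$ will be called an \emph{admissible saddle of order $k$} if it is regular, if $Q=\Hess_zU$ is non-degenerate of index one, and if $Q$ is positive definite on $D^{k-1}_z$ and takes a negative value on $D^k_z$. We fix such a point for the rest of this section and write $F=D^{k-1}_z$. These are the confined directions.

\subsection{The cell problem}

A \emph{chain} is a sequence $\xi=(\xi^0,\dots,\xi^k)$, where $\xi^j$ assigns linearly to each $X\in D^j_z$ a polynomial $\xi^j(X)$ on $T_zM$, such that the polynomials $\xi^k(X)$ are constant and
\begin{align}
\xi^j(X)&=0\;, && X\in D^{j-1}_z,\quad 0\le j\le k\;,\label{e:chain1}\\
\partial_X\xi^j(Y)-\partial_Y\xi^j(X)&=\xi^{j+1}([X,Y])\;, && X,Y\in D^j_z,\quad 0\le j<k\;.\label{e:chain2}
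\end{align}
The right-hand side of \eqref{e:chain2} is well defined by \eqref{e:chain1}. We call the linear form $\xi^k\in(D^k_z/F)^*$ the \emph{end} of the chain. Only derivatives along $F$ occur in \eqref{e:chain2}, so the definition also makes sense for polynomials on $F$. A chain is \emph{homogeneous} if each $\xi^j(X)$ is a homogeneous polynomial of degree $k-j$ on $F$.

Chains describe the possible derivatives of a function which is almost constant in the horizontal directions. To see this, take a chart centred at $z$, identify it with a neighbourhood of $0$ in $T_zM$, and set $x=\eps y$. For $X=\sum X_l(x)\partial_{x_l}$ put $X^\eps=\sum X_l(\eps y)\partial_{y_l}$, so that
\begin{equation}\label{e:bracket}
[X^\eps,Y^\eps]=\eps\,[X,Y]^\eps\;.
\end{equation}
If $g$ is a polynomial in $(\eps,y)$, then $X^\eps g$ has a Taylor expansion in $\eps$ whose coefficients are polynomials in $y$. The symbol $O(\eps^m)$ in the next statement refers to this expansion. By Taylor's formula, such a term is bounded by $C\eps^m(1+|y|)^C$ while $\eps y$ stays in the chart.

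\begin{proposition}\label{prop:chain}
Let $\ell$ be a linear form on $T_zM$ which vanishes on $F$.
\begin{itemize}
\item[(a)] There is a homogeneous chain with end $\ell|_{D^k_z}$.
\item[(b)] For every chain $\xi$ with this end there is a polynomial $g(\eps,y)=\ell(y)+O(\eps)$ such that, for $0\le j\le k$,
\begin{equation}\label{e:real}
X^\eps g=\eps^{k-j}\xi^j(X(z))+O(\eps^{k-j+1})\;,\qquad X\in\CD^j\;.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We prove (b) by downward induction on $j$. For $j=k$ take $g=\ell$. Suppose that \eqref{e:real} holds at all levels above $j$. Since $\xi^{j+1}$ vanishes on $D^j_z$, we have
$$
X^\eps g=\eps^{k-j}\eta(X)+O(\eps^{k-j+1})\;,\qquad X\in\CD^j\;,
$$
for some polynomial $\eta(X)$. Expanding $X$ in a local frame of $D^j$ shows that $\eta(X)$ depends only on $X(z)$. We apply \eqref{e:bracket} to $g$ and compare the coefficients of $\eps^{k-j}$. This gives
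\begin{equation}\label{e:eta}
\partial_X\eta(Y)-\partial_Y\eta(X)=\xi^{j+1}([X,Y])\;,\qquad X,Y\in D^j_z\;.
\end{equation}
Thus $\xi^j-\eta$ is a closed one-form along $D^j_z$. By the Poincar\'e lemma, with the remaining variables as parameters, there is a polynomial $p$ with $\partial_Xp=\xi^j(X)-\eta(X)$ for $X\in D^j_z$. The function $g+\eps^{k-j}p$ satisfies \eqref{e:real} at level $j$, and the higher levels are not affected.

For (a) we run the same induction and choose $\xi^j$ along the way. If $X,Y\in\CD^{j-1}$, then $[X,Y]\in\CD^j$, so the right-hand side of \eqref{e:eta} vanishes. Hence there is a polynomial $q$ with $\eta(X)=\partial_Xq$ for $X\in D^{j-1}_z$. The formula $\xi^j(X)=\eta(X)-\partial_Xq$, for $X\in D^j_z$, satisfies \eqref{e:chain1} and \eqref{e:chain2}. At the end we restrict each $\xi^j$ to $F$ and keep its component of degree $k-j$.
\end{proof}

Let $v$ be $Q$-orthonormal coordinates on $F$. For a polynomial $p=\sum c_\alpha v^\alpha$ define the Fock norm by $|p|_Q^2=\sum\alpha!\,c_\alpha^2$. It does not depend on the choice of $v$. For $\ell\in(D^k_z/F)^*$ we set
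\begin{equation}\label{e:cell}
a(\ell)=\min\Bigl\{\,\sum_{i=1}^d|\xi^0(V_i(z))|_Q^2\;:\;\xi\text{ a homogeneous chain with end }\ell\Bigr\}\;.
\end{equation}
This is a finite-dimensional least squares problem, feasible by Proposition~\ref{prop:chain}, so $a$ is a quadratic form. It is positive definite, because $\xi^0=0$ forces $\xi^1=\dots=\xi^k=0$ by \eqref{e:chain1} and \eqref{e:chain2}.

Let $E$ be the $Q$-orthogonal complement of $F$ in $D^k_z$. We identify it with $D^k_z/F$ and give it the scalar product $\langle\cdot,\cdot\rangle_a$ dual to $a$. The form $Q$ takes a negative value on $E$, and we define
\begin{equation}\label{e:omega}
\omega=\max\bigl\{-Q(X,X)\;:\;X\in E,\ \langle X,X\rangle_a=1\bigr\}>0\;.
\end{equation}
Let $w$ be a maximiser, rescaled so that $Q(w,w)=-1$, and let $\ell_*=-Q(w,\cdot\,)$. Then $\langle w,w\rangle_a=1/\omega$. The form $\ell_*$ vanishes on $F$ and equals $\omega\langle w,\cdot\,\rangle_a$ on $E$. Consequently
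\begin{equation}\label{e:dual}
a(\ell_*)=\omega\;,\qquad\text{and}\qquad \omega\,\ell(w)^2\le a(\ell)\quad\text{for all }\ell\;.
\end{equation}

\subsection{The cost of a crossing}

Choose $X_w\in\CD^k$ with $X_w(z)=w$, and a chart in which $X_w$ is constant. After a linear change of coordinates $x=(x_1,x')$ we may assume that
$$
X_w=\partial_{x_1}\;,\qquad Q(x,x)=-x_1^2+|x'|^2\;,
$$
and that $F$ is a coordinate subspace of $\{x_1=0\}$. We write $y=x/\eps=(s,y')$, so that $\ell_*(y)=s$. The coordinates of $y'$ which belong to $F$ are denoted by $v$.

Let $\phi$ and $\gamma$ be the standard Gaussian densities on $\mathbb R$ and $\mathbb R^{n-1}$. Fix a smooth even function $\chi$, non-increasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. With $R=\log(1/\eps)$, put
$$
\Phi(s)=c_R\int_{-\infty}^s\chi(r/R)\,\phi(r)\,dr\;,\qquad \rho(y)=\chi(s/R)\,\chi(4|y'|/R)\,\gamma(y')\;,
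$$
where $c_R=1+o(1)$ is such that $\Phi(\infty)=1$. The rescaled energy near the saddle is
$$
\CJ(f)=\eps^{-2k}\int_{|y|\le6R}\sum_i(V_i^\eps f)^2\;\frac{\gamma(y')}{\phi(s)}\,dy\;.
$$

\begin{proposition}\label{prop:local}
\begin{itemize}
\item[(a)] There is a polynomial $g(\eps,y)=s+O(\eps)$ such that $\CJ(\Phi(g))\le\omega+o(1)$.
\item[(b)] For every smooth function $f$,
$$
\omega\Bigl(\int\rho\,\partial_sf\,dy\Bigr)^2\le(1+o(1))\,\CJ(f)\;.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathrm{He}_\alpha$ be the Hermite polynomials, defined by $(-\partial_v)^\alpha\gamma=\mathrm{He}_\alpha(v)\gamma$. They are orthogonal in $L^2(\gamma)$ with squared norms $\alpha!$.

(a) The linear map $v^\alpha\mapsto\mathrm{He}_\alpha(v)$ commutes with derivatives and fixes constants, so it sends chains to chains. We apply it to a minimiser of \eqref{e:cell} for $\ell_*$ and regard the resulting polynomials as functions on $T_zM$. Proposition~\ref{prop:chain}(b) and \eqref{e:dual} then give $g=s+O(\eps)$ with
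$$
V_i^\eps g=\eps^kP_i(v)+O(\eps^{k+1})\;,\qquad \sum_i\int P_i^2\,\gamma\,dy'=\omega\;.
$$
For $|y|\le6R$ we have $|g-s|\le C\eps R^C$, and therefore $\Phi'(g)\le(1+o(1))\phi(s)$. Hence
$$
\CJ(\Phi(g))\le(1+o(1))\int\sum_i\bigl(|P_i(v)|+C\eps R^C\bigr)^2\phi(s)\gamma(y')\,dy=\omega+o(1)\;.
$$

(b) By homogeneity it suffices to consider a sequence $\eps\to0$ and functions $f=f_\eps$ with $\CJ(f)\le1$, and to show that every subsequence has a further subsequence along which $\int\rho\,\partial_sf\,dy$ converges to a number of modulus at most $\omega^{-1/2}$. We shall extract a homogeneous chain from the derivatives of $f$.

For $X\in\CD^j$ and a smooth function $\zeta$ supported in $\{|y|\le6R\}$, put
$$
T_j(X,\zeta)=\eps^{j-k}\int\zeta\,X^\eps f\,dy\;,\qquad
\|\zeta\|_j^2=\sum_{|\alpha|\le j}\int(\partial^\alpha\zeta)^2\,\frac{\phi(s)}{\gamma(y')}\,dy\;.
$$
Let $X,Y\in\CD^j$, let $b$ be a smooth function, and let a star denote the adjoint for Lebesgue measure. Then
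\begin{align}
T_j(bX,\zeta)&=T_j\bigl(X,b(\eps\,\cdot)\zeta\bigr)\;,\label{e:T1}\\
T_{j+1}(X,\zeta)&=\eps\,T_j(X,\zeta)\;,\label{e:T2}\\
T_{j+1}([X,Y],\zeta)&=T_j\bigl(Y,(X^\eps)^*\zeta\bigr)-T_j\bigl(X,(Y^\eps)^*\zeta\bigr)\;,\label{e:T3}
\end{align}
the last identity being a consequence of \eqref{e:bracket}. By the Cauchy--Schwarz inequality, the functionals $T_0(V_i,\cdot\,)$ have norms $\theta_i$ with respect to $\|\cdot\|_0$ such that $\sum\theta_i^2\le1$. The three identities then give, by induction on $j$,
\begin{equation}\label{e:apriori}
|T_j(X,\zeta)|\le C_X\|\zeta\|_j\;,\qquad X\in\CD^j\;.
\end{equation}

Set $\rho_\alpha=(-\partial_v)^\alpha\rho$. Every derivative of $\rho$ is bounded by $C(1+|y'|)^C\gamma(y')$, so the norms $\|\rho_\alpha\|_j$ stay bounded as $\eps\to0$. For $X\in\CD^j$ define a homogeneous polynomial on $F$ by
$$
\xi^j_\eps(X)=\sum_{|\alpha|=k-j}\frac{v^\alpha}{\alpha!}\;T_j(X,\rho_\alpha)\;.
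$$
Its coefficients are bounded, by \eqref{e:apriori}. We pass to a subsequence along which they converge for all $X$ in fixed local frames of $D^0,\dots,D^k$.

On the support of $\rho$, the function $b(\eps y)-b(0)$ and each of its derivatives is $O(\eps R)$. So \eqref{e:T1} and \eqref{e:apriori} show that $\xi^j_\eps(X)$ converges for every $X\in\CD^j$, to a limit $\xi^j(X(z))$ which is linear in $X(z)$. Identity \eqref{e:T2} gives \eqref{e:chain1}. For the same reason as above,
$$
\bigl\|(X^\eps)^*\rho_\alpha+\partial_{X(z)}\rho_\alpha\bigr\|_j=O(\eps R)\;.
$$
If $j<k$ and $X,Y\in\CD^j$, then $X(z)\in F$ and
$$
\partial_{X(z)}\,\xi^j_\eps(Y)=\sum_{|\alpha|=k-j-1}\frac{v^\alpha}{\alpha!}\;T_j\bigl(Y,-\partial_{X(z)}\rho_\alpha\bigr)\;.
$$
Therefore \eqref{e:T3} becomes \eqref{e:chain2} in the limit, and $\xi$ is a homogeneous chain. Since $X_w^\eps=\partial_s$, its end $\ell$ satisfies
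$$
\ell(w)=\lim T_k(X_w,\rho)=\lim\int\rho\,\partial_sf\,dy\;.
$$

It remains to bound the cost of $\xi$. The norm $\|\rho_\alpha-\mathrm{He}_\alpha\gamma\|_0$ tends to zero. Thus the Gram matrix of the functions $\rho_\alpha/\sqrt{\alpha!}$, $|\alpha|=k$, tends to the identity, and Bessel's inequality gives
$$
a(\ell)\le\sum_i|\xi^0(V_i(z))|_Q^2=\lim\sum_i\sum_{|\alpha|=k}\frac{T_0(V_i,\rho_\alpha)^2}{\alpha!}\le1\;.
$$
By \eqref{e:dual} we conclude that $\omega\,\ell(w)^2\le1$.
\end{proof}

\begin{remark}
Identity \eqref{e:T3} expresses an element of $\CD^j$ as $\sum_i A_iV_i$, where the $A_i$ are differential operators of order $j$. This is an algebraic solution of an underdetermined linear equation in the sense of Gromov \cite[Section 2.3.8]{Gro}. The derived flag appears because at the scale $\eps$ only the order of the $A_i$ matters, and not the directions in which they differentiate.
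\end{remark}

\section{Spectral gaps for generic potentials}\label{sec:gaps}

Let $U$ be a Morse function whose critical points have pairwise distinct values. Denote its global minimum by $m_0$ and its other local minima by $m_1,\dots,m_J$. For $j\ge1$, let $\sigma_j$ be the lowest level at which $m_j$ can be joined to a point where $U<U(m_j)$. The \emph{depth} of $m_j$ is $H_j=\sigma_j-U(m_j)$, and its \emph{well} $W_j$ is the component of $\{U<\sigma_j\}$ which contains it. We put $W_0=M$. The function $U$ attains its minimum on $\overline{W_j}$ only at $m_j$.

By Morse theory, the unique critical point $z_j$ at level $\sigma_j$ has index one. It joins $W_j$ to a second component $W_j'$ of $\{U<\sigma_j\}$, whose lowest point $m_{j'}$ satisfies $U(m_{j'})<U(m_j)$. Either $j'=0$ or $\sigma_{j'}\ge\sigma_j$, and in the second case $H_{j'}>H_j$.

\begin{assumption}\label{ass:generic}
The function $U$ is as above, the minima are numbered so that $H_1>H_2>\dots>H_J$, and every $z_j$ is an admissible saddle.
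\end{assumption}

In particular $j'<j$. For given vector fields, the assumption holds on an open dense subset of $C^\infty(M)$. Indeed, the conditions are open. They can be achieved by moving the critical points into the regular set with a diffeomorphism close to the identity, and then perturbing the Hessians and the critical values.

We write $k_j$ for the order of $z_j$ and $\omega_j$ for the constant \eqref{e:omega}. Determinants of Hessians are computed in bases of unit $\mu$-volume. Put
$$
\Vol_j=\int_{W_j}e^{-U/\eps^2}d\mu\;,\qquad
\Capa_j=\frac{\omega_j}{4\pi}\,\eps^{2k_j}\,\frac{(2\pi\eps^2)^{n/2}}{\sqrt{|\det\Hess_{z_j}U|}}\;e^{-\sigma_j/\eps^2}\;.
$$
By Laplace's method,
\begin{equation}\label{e:Laplace}
\Vol_j=(1+o(1))\,\frac{(2\pi\eps^2)^{n/2}}{\sqrt{\det\Hess_{m_j}U}}\;e^{-U(m_j)/\eps^2}\;.
\end{equation}

\begin{proposition}\label{prop:cap}
Let Assumption~\ref{ass:generic} hold and let $1\le j\le J$.
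\begin{itemize}
\item[(a)] There is a function $\psi_j:M\to[0,1]$, smooth in $(\eps,x)$, which equals $\one_{W_j}$ on $\{U\le\sigma_j-3\eps^2R^2\}$ and satisfies
$$
\CI(\psi_j)\le(1+o(1))\Capa_j\;,\qquad|\partial_\eps\psi_j|\le\eps^{-N}\;.
$$
\item[(b)] For every smooth function $f$,
$$
\Capa_j\,\bigl(\bar f(m_j)-\bar f(m_{j'})\bigr)^2\le(1+o(1))\,\CI(f)\;.
$$
\end{itemize}
\end{proposition}

\begin{proof}
We drop the index $j$ and use the chart of Section~\ref{sec:saddle} at $z$. The density of $\mu$ at the origin of this chart is $|\det\Hess_zU|^{-1/2}$. For $|y|\le6R$ we have
$$
U=\sigma+\tfrac{\eps^2}{2}\bigl(-s^2+|y'|^2\bigr)+O(\eps^3R^3)\;.
$$
A change of variables shows that, for every Borel subset $K$ of this ball,
\begin{equation}\label{e:IJ}
\CI_K(f)=(1+o(1))\,\frac{\Capa}{\omega}\,\CJ_K(f)\;,
\end{equation}
where the subscript means that the integral is restricted to $K$.

In a small fixed ball $O$ around $z$ we have $U-\sigma\ge\frac14|x'|^2-x_1^2$. The set $\{U<\sigma\}$ has two local components at $z$, one on each side of $\{x_1=0\}$. Changing the sign of $w$ if necessary, we may assume that $W$ contains the one with $x_1>0$.

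(a) Away from $z$ the level set $\{U=\sigma\}$ is a smooth hypersurface, so $\overline W$ meets the closure of $\{U<\sigma\}\setminus W$ only at $z$. By compactness, for a small fixed $\eta>0$ there is a locally constant function $\theta$ on
$$
\{U<\sigma+\eta\}\setminus\bigl(O\cap\{x_1=0\}\bigr)
$$
which equals $\one_W$ on $\{U<\sigma\}$ and $\one_{\{x_1>0\}}$ in $O$.

Let $\Omega=\{U<\sigma+2\eps^2R^2\}$ and $S=\Omega\cap O\cap\{|s|\le2R\}$. On $S$ we have $|y|\le6R$ and $U>\sigma-3\eps^2R^2$. With $g$ as in Proposition~\ref{prop:local}(a), define $\tilde\psi=\Phi(g)$ on $S$ and $\tilde\psi=\theta$ on $\Omega\setminus S$. The two formulas agree for $R+1\le|s|\le2R$, so $\tilde\psi$ is smooth on $\Omega$. Set
$$
\psi=\tilde\psi\;\chi\Bigl(\frac{(U-\sigma)_+}{2\eps^2R^2}\Bigr)\;,
$$
extended by zero. The derivatives of $\tilde\psi$ contribute at most $(1+o(1))\Capa$ to $\CI(\psi)$, by \eqref{e:IJ} and Proposition~\ref{prop:local}(a). The derivatives of the second factor are supported in $\{U\ge\sigma+\eps^2R^2\}$. They contribute at most $\eps^{-N}e^{-R^2}e^{-\sigma/\eps^2}=o(\Capa)$, because $e^{-R^2}$ is smaller than any power of $\eps$. The other properties are clear from the formulas.

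(b) An integration by parts gives
$$
\int\rho\,\partial_sf\,dy=c_R'\Bigl(\int f\,d\nu_+-\int f\,d\nu_-\Bigr)\;,
$$
where $c_R'=1+o(1)$ and $\nu_\pm$ is the probability measure proportional to $|\partial_s\rho|\,dy$ on $\{\pm s>0\}$. By Proposition~\ref{prop:local}(b) and \eqref{e:IJ},
$$
\Capa\,\Bigl(\int f\,d\nu_+-\int f\,d\nu_-\Bigr)^2\le(1+o(1))\,\CI(f)\;.
$$

The measures $\nu_\pm$ have densities at most $\eps^{-N}$ with respect to $\mu$. On their supports $|s|\ge R/2$ and $|y'|\le R/4$, so that $U\le L:=\sigma-\eps^2R^2/12$. There is no critical value in $[L,\sigma)$, and hence $W\cap\{U\le L\}$ is a deformation retract of $W$. In particular it is path connected. Proposition~\ref{prop:rough} now gives
$$
\Bigl(\int f\,d\nu_+-\bar f(m_j)\Bigr)^2\le\eps^{-N}e^{-R^2/12}\,e^{\sigma/\eps^2}\,\CI(f)=o(1)\,\frac{\CI(f)}{\Capa}\;.
$$
The same argument in $W'$ compares $\int f\,d\nu_-$ with $\bar f(m_{j'})$.
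\end{proof}

We can now prove the main result.

\begin{theorem}\label{theo:EK}
Under Assumption~\ref{ass:generic} one has, for $1\le j\le J$ and as $\eps\to0$,
$$
\lambda_j=(1+o(1))\;\frac{\omega_j}{4\pi}\;\eps^{2k_j}\,\sqrt{\frac{\det\Hess_{m_j}U}{|\det\Hess_{z_j}U|}}\;e^{-H_j/\eps^2}\;.
$$
The rest of the spectrum satisfies $\lambda_{J+1}\ge\eps^N$.
\end{theorem}

\begin{proof}
Put $\Lambda_j=\Capa_j/\Vol_j$. By \eqref{e:Laplace} we have to show that $\lambda_j\sim\Lambda_j$. Note that $\Lambda_i=o(\Lambda_j)$ for $i<j$.

For the upper bound let $\psi_0=1$. By Proposition~\ref{prop:cap}(a),
\begin{equation}\label{e:close}
\|\psi_i-\one_{W_i}\|^2\le e^{-\delta/\eps^2}\Vol_i\;.
\end{equation}
The scalar product of $\one_{W_i}$ and $\one_{W_l}$ is at most $\min(\Vol_i,\Vol_l)$. For $i\ne l$ this is $o(\sqrt{\Vol_i\Vol_l})$, since $U(m_i)\neq U(m_l)$. The functions $\psi_i/\sqrt{\Vol_i}$ are therefore asymptotically orthonormal. For $f=\sum_{i\le j}c_i\psi_i/\sqrt{\Vol_i}$ we get
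$$
\sqrt{\CI(f)}\le(1+o(1))\sum_{1\le i\le j}|c_i|\sqrt{\Lambda_i}\le(1+o(1))\sqrt{\Lambda_j}\,\|f\|\;,
$$
and so $\lambda_j\le(1+o(1))\Lambda_j$.

For the lower bound, let $A_i$ be the set of points $x$ such that $m_i$ is the lowest point of the component of $\{U\le U(x)\}$ containing $x$. These sets partition $M$, and $A_i\subset W_i$. Proposition~\ref{prop:rough} with $L=U$, applied to each $A_i$, yields
\begin{equation}\label{e:split}
\|f\|\le\sum_{i=0}^Jb_i+\eps^{-N}\sqrt{\CI(f)}\;,\qquad b_i=|\bar f(m_i)|\sqrt{\Vol_i}\;.
\end{equation}
Imposing the $J+1$ linear conditions $\bar f(m_i)=0$ shows that $\lambda_{J+1}\ge\eps^N$.

Now impose only the $j$ conditions $\bar f(m_0)=\dots=\bar f(m_{j-1})=0$. Since $\Vol_i=o(\Vol_{i'})$, Proposition~\ref{prop:cap}(b) gives
$$
b_i\le(1+o(1))\sqrt{\CI(f)/\Lambda_i}+o(1)\,b_{i'}\;,\qquad i\ge j\;.
$$
Recall that $i'<i$. Hence $b_j\le(1+o(1))\sqrt{\CI(f)/\Lambda_j}$, and by induction $b_i=o(1)\sqrt{\CI(f)/\Lambda_j}$ for $i>j$. By \eqref{e:split} we obtain $\Lambda_j\|f\|^2\le(1+o(1))\CI(f)$, and the min-max principle completes the proof.
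\end{proof}

The spectral gap is also the rate at which the deepest non-global well is emptied.

\begin{corollary}\label{cor:eigen}
Let Assumption~\ref{ass:generic} hold with $J\ge1$. Put $W=W_1$, $q=\mu_\eps(W)$ and $\varphi_*=\one_W/\sqrt q$. One of the two normalised eigenfunctions $\varphi$ associated with $\lambda_1$ satisfies
$$
\|\varphi-\varphi_*\|_{L^2(\mu_\eps)}\le e^{-\delta/\eps^2}\;.
$$
If $Y_0$ has law $\mu_\eps(\,\cdot\mid W)$, then $\P(Y_t\in W)=e^{-\lambda_1t}+o(1)$ uniformly in $t\ge0$.
\end{corollary}

\begin{proof}
By \eqref{e:close}, the function $\psi_1/\sqrt q$ is exponentially close to the unit vector $\varphi_*$. Its mean is $O(\sqrt q)$. Its component orthogonal to $1$ and $\varphi$ has squared norm at most $2\lambda_1/\lambda_2$, by Proposition~\ref{prop:cap}(a). Both quantities are exponentially small, which proves the first claim. The second follows because $\P(Y_t\in W)$ is the scalar product of $\varphi_*$ and $e^{t\CL_\eps}\varphi_*$.
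\end{proof}

\subsection{Examples}

If $k=0$, then $a(\ell)=\sum_i\ell(V_i)^2$, and $-\omega$ is the negative eigenvalue of the matrix $Q(V_i,V_l)$. For elliptic vector fields we recover the classical formula.

Suppose next that $k=1$ and that the $V_i(z)$ are linearly independent. A constant rotation of the $V_i$ does not change $\CL_\eps$, so we may assume that $Q(V_i,V_l)=q_i\delta_{il}$. With $t_{il}=\partial_{V_i}\xi^0(V_l)$, problem \eqref{e:cell} asks for the minimum of $\sum t_{il}^2/q_i$ subject to $t_{il}-t_{li}=\ell([V_i,V_l])$. Thus
\begin{equation}\label{e:step2}
a(\ell)=\sum_{i<l}\frac{\ell([V_i,V_l])^2}{q_i+q_l}\;.
\end{equation}

\begin{corollary}\label{cor:su2}
Let $M$ be $SU(2)$ or a three-dimensional Heisenberg nilmanifold, with two invariant generators $V_1,V_2$. Write the Hessian at an admissible saddle as a matrix $Q$ in the basis $V_1,V_2,[V_1,V_2]$, and let $Q_0$ be its upper left $2\times2$ block. If $Q_0$ has a negative eigenvalue, then $k=0$ and $\omega$ is the modulus of this eigenvalue. Otherwise
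$$
k=1\;,\qquad\omega=\frac{|\det Q|}{\det Q_0\;\operatorname{tr}Q_0}\;.
$$
\end{corollary}

\begin{proof}
In the second case let $X$ be the $Q$-orthogonal projection of $[V_1,V_2]$ on $E$. Then $Q(X,X)=\det Q/\det Q_0$, and $\langle X,X\rangle_a=\operatorname{tr}Q_0$ by \eqref{e:step2}.
\end{proof}

\begin{corollary}\label{cor:engel}
Let $M$ be an Engel nilmanifold with generators $V_1,V_2$, whose only non-zero basic brackets are $[V_1,V_2]=V_3$ and $[V_1,V_3]=V_4$. If $Q=\operatorname{diag}(q_1,q_2,q_3,-q_4)$ in this basis, with all $q_i>0$, then
$$
k=2\;,\qquad\omega=\frac{q_4}{q_1(2q_1+q_2)}\;.
$$
\end{corollary}

\begin{proof}
Let $x_1,x_2,x_3$ be the coordinates on $F$ dual to $V_1,V_2,V_3$, and let $\ell(V_4)=1$. The conditions on a homogeneous chain say that $\xi^1(V_3)=x_1+bx_3$ for some $b$, and that this equals $\partial_1\xi^0(V_2)-\partial_2\xi^0(V_1)$. Distinct monomials are orthogonal, so a minimiser has the form $\xi^0(V_2)=\alpha x_1^2/2$ and $\xi^0(V_1)=(\alpha-1)x_1x_2$. Its cost is $\alpha^2/(2q_1^2)+(1-\alpha)^2/(q_1q_2)$, whose minimum is $1/(2q_1^2+q_1q_2)$.
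\end{proof}

\begin{remark}
Composing $U$ with a diffeomorphism, one can place $z_1$ at any regular point $z$ and prescribe any non-degenerate Hessian of index one there. Hence every $k$ with $D^k_z\ne D^{k-1}_z$ is the value of $k_1$ for a non-empty open set of potentials. The theorem says nothing about saddles at singular points of the flag, or about Hessians which are semi-definite and degenerate on one of its levels. Both situations disappear under a small perturbation of $U$.
\end{remark}

\section{A sharp result on simulated annealing}

In this section Assumption~\ref{ass:generic} holds with $J\ge1$, and we put $H_2=0$ if $J=1$. Let $Z$ be the diffusion with generator $\CL_{\eps(t)}$ and an arbitrary initial law. We write $\beta(t)=\eps(t)^{-2}$ for the inverse temperature.

\begin{assumption}\label{ass:schedule}
The function $\beta$ is smooth and positive, and it tends to infinity. There is $h>H_2$ such that $0\le\beta'(t)\le e^{-h\beta(t)}$ for all large $t$.
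\end{assumption}

Since $H_2<H_1$, this allows schedules which are considerably faster than the critical one.

\begin{theorem}\label{theo:anneal}
Under Assumptions~\ref{ass:generic} and \ref{ass:schedule}, the process $Z_t$ converges in probability to the global minimum $m_0$ if and only if
\begin{equation}\label{e:test}
\int_0^\infty\eps(t)^{2k_1}\,e^{-H_1/\eps(t)^2}\,dt=\infty\;.
\end{equation}
\end{theorem}

The proof refines the $L^2$ method of \cite{HKS} and combines it with the monotonicity of the free energy, a tool which goes back to Miclo \cite{Mic}.

\begin{proof}
We normalise $U(m_0)=0$ and consider only large times. All the objects of Corollary~\ref{cor:eigen} are evaluated at $\eps=\eps(t)$. We write $|\cdot|$ for the norm of $L^2(\mu_\eps)$ and $\CE(f,g)=\frac{\eps^2}2\int\Gamma(f,g)\,d\mu_\eps$, with $\CE(f)=\CE(f,f)$. By Theorem~\ref{theo:EK}, condition \eqref{e:test} means that $\int^\infty\lambda_1\,dt=\infty$, and
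\begin{equation}\label{e:slow}
\beta'\le e^{-h\beta}\le e^{-\delta\beta}\lambda_2\;.
\end{equation}
For $t>0$ the law of $Z_t$ has a density $p_t$ with respect to $\mu$. It is smooth by H\"ormander's theorem \cite{Hor} and strictly positive by Bony's maximum principle \cite{Bony}. Let $f=f_t$ be the density with respect to $\mu_\eps$.

\smallskip
\emph{An a priori bound.} Put $u(t)=q\,|f|^2$, and let $\bar U$ be the mean of $U$ under $\mu_\eps(\,\cdot\mid W)$. Differentiating both factors of $u$ gives
$$
u'=-2q\,\CE(f)+\beta'q\int(U-\bar U)f^2\,d\mu_\eps\;.
$$
Write $f=1+b\varphi+r$ with $r$ orthogonal to $1$ and $\varphi$, so that $|b|\le|f|$ and $\lambda_2|r|^2\le\CE(f)$. The choice of $\bar U$ means that $\int(U-\bar U)\varphi_*^2\,d\mu_\eps=0$. By Corollary~\ref{cor:eigen},
$$
\Bigl|\int(U-\bar U)f^2\,d\mu_\eps\Bigr|\le C\,|f|\,|f-b\varphi_*|\le C\,|f|\,\bigl(1+e^{-\delta\beta}|f|+|r|\bigr)\;.
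$$
The term containing $r$ contributes to $u'$ at most
$$
C\beta'\sqrt{u\,q\,\CE(f)/\lambda_2}\le q\,\CE(f)+C(\beta')^2u/\lambda_2\;.
$$
Using \eqref{e:slow} and $q\le e^{-\delta\beta}$, we arrive at
\begin{equation}\label{e:ODE}
u'\le-q\,\CE(f)+C\beta'e^{-\delta\beta}(1+u)\;.
\end{equation}
The function $\beta'e^{-\delta\beta}$ is integrable. Hence $u$ has a finite limit and, for all large $t_0$,
\begin{equation}\label{e:bound}
\sup_{t\ge t_0}u(t)+\int_{t_0}^\infty q\,\CE(f)\,dt\le C\bigl(1+u(t_0)\bigr)\;,
\end{equation}
where $C$ depends neither on $t_0$ nor on the initial law.

\smallskip
\emph{Sufficiency.} Assume \eqref{e:test}. We have $q\,\CE(f)\ge\lambda_1(u-q)\ge0$, so \eqref{e:bound} forces the limit of $u$ to be zero. By the Cauchy--Schwarz inequality, $\P(Z_t\in W)\le\sqrt{u(t)}\to0$.

To deal with the other wells, consider the free energy
$$
\CF(t)=\E\,U(Z_t)+\eps^2\int p_t\log p_t\,d\mu\;.
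$$
Both terms are non-negative, and $U+\eps^2\log p_t$ differs from $\eps^2\log f$ by a constant. Therefore
$$
\CF'=-4\eps^2\,\CE(\sqrt f)+(\eps^2)'\int p_t\log p_t\,d\mu\le-4\eps^2\,\CE(\sqrt f)\;.
$$
So $\CF$ is eventually non-increasing, and $\eps^2\CE(\sqrt f)$ is integrable at infinity. On the other hand $\int^\infty\eps^2e^{-h\beta}\,dt\ge\int^\infty\beta'/\beta\,dt=\infty$. Hence there are times $t_l\to\infty$ at which $\CE(\sqrt f)\le e^{-h\beta}=o(\lambda_2)$.

At these times $\sqrt f=b_0+b_1\varphi_*+o(1)$ in $L^2(\mu_\eps)$, with $|b_0|,|b_1|\le1$. Taking the scalar product with $\varphi_*$ gives $|b_1|\le\sqrt{\P(Z_{t_l}\in W)}+o(1)\to0$. Since $\int U\,d\mu_\eps\to0$, it follows that $\E\,U(Z_{t_l})\to0$. At the same times,
$$
\int\Gamma(\sqrt{p_t},\sqrt{p_t})\,d\mu\le4\beta\,\CE(\sqrt f)+C\beta^2\le C\beta^2\;.
$$
By Jensen's inequality and \eqref{e:Sob},
$$
\int p_t\log p_t\,d\mu\le\kappa^{-1}\log\int p_t^{1+\kappa}\,d\mu\le C\log\beta\;.
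$$
Thus $\CF(t_l)\to0$. By monotonicity $\CF(t)\to0$, so $\E\,U(Z_t)\to0$, and $Z_t\to m_0$ in probability.

\smallskip
\emph{Necessity.} Assume that $\int^\infty\lambda_1\,dt<\infty$. Fix a smooth function $\zeta:M\to[0,1]$ with compact support in $W$ which equals $1$ near $m_1$. We first start the process at a large time $t_0$, with law proportional to $\zeta\mu_{\eps(t_0)}$. Then $u(t_0)\le2$, and the right-hand side of \eqref{e:bound} is bounded independently of $t_0$.

Let $\psi=\psi_1$ be the function of Proposition~\ref{prop:cap}(a) at $\eps=\eps(t)$. It equals $1$ on the support of $\zeta$, it vanishes on a fixed neighbourhood of $m_0$, and $\CE(\psi)\le2\lambda_1q$. The derivative $\partial_\beta\psi$ is at most $\eps^{-N}$ and is supported in $\{U\ge\sigma_1-3\eps^2R^2\}$, so that $|\partial_\beta\psi|\le e^{-\delta\beta}\sqrt q$ in $L^2(\mu_\eps)$. Hence
$$
\frac{d}{dt}\,\E\,\psi(Z_t)=-\CE(\psi,f)+\beta'\int\partial_\beta\psi\,f\,d\mu_\eps
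\ge-\sqrt{2\lambda_1}\sqrt{q\,\CE(f)}-\beta'e^{-\delta\beta}\sqrt u\;.
$$
Integrating and using \eqref{e:bound}, we find for all $t\ge t_0$ that
$$
\E\,\psi(Z_t)\ge1-C\Bigl(\int_{t_0}^\infty\lambda_1\,dt\Bigr)^{1/2}-Ce^{-\delta\beta(t_0)}\ge\frac12\;,
$$
provided that $t_0$ is large enough. For an arbitrary initial law, $p_{t_0}$ is bounded from below, so the law of $Z_{t_0}$ dominates a positive multiple of the one just considered. By the Markov property $\liminf_{t\to\infty}\E\,\psi(Z_t)>0$, and $Z_t$ does not converge to $m_0$.
\end{proof}

\begin{corollary}\label{cor:log}
Let $\eps(t)=c/\sqrt{\log(2+t)}$ with $c^2>H_2$. The algorithm converges if $c^2>H_1$ and fails if $c^2<H_1$. For $c^2=H_1$ it converges if and only if $k_1\le1$.
\end{corollary}

\begin{proof}
Assumption~\ref{ass:schedule} holds for every $h\in(H_2,c^2)$, and the integrand in \eqref{e:test} is a constant multiple of $(2+t)^{-H_1/c^2}(\log(2+t))^{-k_1}$.
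\end{proof}

\begin{remark}
On $SU(2)$, on the Heisenberg nilmanifolds, and more generally whenever $D^1=TM$, one has $k_1\le1$. In the range of Corollary~\ref{cor:log}, the hypoelliptic algorithm of \cite{BHT} then converges for exactly the same constants $c$ as an elliptic one, including the critical constant. If $z_1$ is a saddle as in Corollary~\ref{cor:engel}, it fails at the critical constant, while an elliptic algorithm succeeds. In general, a schedule given for large $t$ by $H_1\beta(t)=\log t-\alpha\log\log t$ succeeds if and only if $\alpha\ge k_1-1$.
\end{remark}

\end{document}
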